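\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\T{\mathbb T}
\newcommand\cT{\mathcal T}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cK{\mathcal K}
\newcommand\cQ{\mathcal Q}
\newcommand\fa{\mathfrak a}
\newcommand\ff{\mathfrak f}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\amp{amp}
\DeclareMathOperator\area{area}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\st{st}

\begin{document}
\title{A phase transition for hard disks in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

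\begin{abstract}
We prove that the hard disk model in the Euclidean plane has a phase transition. At every sufficiently large activity there is a translation-invariant Gibbs measure with long-range orientational order, and its rotations form a continuum of distinct Gibbs measures. Vacancies, dislocations and grain boundaries are all allowed. The proof transforms the model exactly, one scale at a time, into an elastic lattice with ever rarer defects.
\end{abstract}
\maketitle

\section{Introduction}

A Gibbs point process describes particles in the continuum that interact through a potential. The simplest interaction is mutual exclusion, which in the plane gives the \emph{hard disk model}. Simulations show that hard disks freeze at high density \cite{BK}. The rigorous theory has mostly concerned low density, where there is one Gibbs measure, correlations decay, and the partition function can be approximated efficiently \cite{JMR,GJM}.

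Jenssen, Michelen and Ravichandran \cite{JMR} gave deterministic algorithms that apply up to the first phase transition, and pointed to the existence of such transitions as a major open problem. For hard spheres in Euclidean space it has remained open in every dimension $d\ge2$; see \cite{BMP}. In this paper we show that uniqueness of the Gibbs measure fails for $d=2$.

\subsection{Formal definition of the model}
A \emph{packing} is a subset of $\R^2=\mathbb C$ whose points are at mutual distance at least $1$. A law $\mu$ on packings is a \emph{Gibbs measure at activity $\lambda$} if the following holds for each bounded measurable $S$. Given the points outside $S$, the points in $S$ form a Poisson process of intensity $\lambda$, conditioned on the union being a packing.

Fix a Lipschitz function $\varpi:\R\to[0,1]$ that equals $1$ on $[0.9,1.1]$ and vanishes outside $[0.8,1.2]$. The \emph{orientational order parameter} of a translation-invariant $\mu$ is
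\[
\Psi(\mu)=\frac1{4\sqrt3}\,\E_\mu\sum_{x\in[0,1)^2}\ \sum_{y\ne x}\varpi(|x-y|)\,e^{6i\arg(x-y)} ,
\]
where $x,y$ are points of the packing. A randomly translated triangular close packing has $|\Psi|=1$, and a rotation-invariant measure has $\Psi=0$.

\subsection{Statement of results}
\begin{theorem}\label{th:main}
There are $\lambda_0,c>0$ such that for every $\lambda\ge\lambda_0$ the hard disk model has a translation-invariant ergodic Gibbs measure $\mu$ with $|\Psi(\mu)|\ge1-(\log\lambda)^{-c}$.
\end{theorem}

Rotation by $\theta$ multiplies $\Psi$ by $e^{6i\theta}$, and distinct ergodic measures are mutually singular. Since the Gibbs measure is unique for small $\lambda$ (see \cite{GJM}), we obtain the following.

\begin{corollary}
The hard disk model in $\R^2$ has a phase transition. For every $\lambda\ge\lambda_0$ it has a continuum of mutually singular Gibbs measures, none of which is rotation invariant.
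\end{corollary}

We make no claim about the location or order of the transition, or about singularities of the pressure.

\medskip\noindent\textbf{A note on parameters and asymptotic notation.}
In the proof the disks have diameter $D$ and activity $z=e^D$, so that $\lambda=D^2e^D$, and $D$ is large. Put $N=\lceil\log^2D\rceil$ and $r=N^2$. The parameters
\[
1/w,\quad M,\quad \ell_0,\quad n_0,\quad n_1,\quad n,\quad A
\]
are fixed powers of $N$, each exponent being large in terms of the preceding ones. The letters $C,c$ denote absolute constants. We write $N^*$ for a power of $N$ whose exponent may depend on those of the parameters already in use, \emph{but never on that of $A$}, and $a\lesssim b$ means $a\le N^*b$. The letter $\delta$ denotes any quantity bounded by $D^{-c}$. It absorbs factors $N^{O(\log N)}$.

\subsection{Context and related work}
Richthammer \cite{Ri} proved that every hard disk Gibbs measure is translation invariant, so rotation is the symmetry that can be broken. Aristoff \cite{Ar} and Magazinov \cite{Ma} proved percolation at high activity. Bowen, Michelen and Perkins \cite{BMP} proved a phase transition in the hyperbolic plane, by an argument that depends on non-amenability. Euclidean transitions are known for other interactions, for instance \cite{HJLP,OA}.

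The closest results concern particles that are constrained to form a deformed lattice. Merkl and Rolles \cite{MR} and Heydenreich, Merkl and Rolles \cite{HMR} proved orientational order in such models, the latter with isolated vacancies. Ga\'al \cite{Ga} did so for hard disks. Aumann \cite{Au} and Giuliani and Theil \cite{GT} treated elastic models with dislocations.

\subsection{Our approach}
Near close packing, a defect-free crystal is roughly uniform on a polytope, as in the work of Salsburg and Wood \cite{SW}. In Section~\ref{sec:ref} we smooth its walls and extend it to a rotation-invariant reference energy. In Section~\ref{sec:scheme} we replace isolated defects without topological charge by perfect crystal, and add their weight to the energy. This is an exact identity, and the task is to show that the added terms are small.

The reference energy is flat in most places. Section~\ref{sec:convex} shows that it is nevertheless uniformly convex in an averaged sense. Section~\ref{sec:free} computes the free energy of an unstrained region of arbitrary topology, with an error per Whitney cell that does not depend on the size of the cell. This precision detects the logarithmic energy of a dislocation, and leads to a Peierls estimate in Section~\ref{sec:peierls}.

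Several ideas are borrowed. The multiscale separation of neutral and charged defects is that of Fr\"ohlich and Spencer \cite{FS}. We use the Helffer--Sj\"ostrand representation \cite{HS} as Naddaf and Spencer \cite{NS} did, together with Combes--Thomas weights. Regaining convexity by a partial integration appears in \cite{CDM}. Cutoffs adapted to nearly touching disks come from \cite{Ri}, and the use of geometric rigidity from \cite{HMR}.

We use the following standard results.
\begin{itemize}
\item Marginals of log-concave functions are log-concave. If $h^{1/m}$ is concave on the support of $h$, then integrating out $d$ variables gives a function whose power $1/(m+d)$ is concave on its support \cite{BL}.
\item A Poincar\'e inequality implies exponential concentration of Lipschitz functions.
\item On a planar ball, $\min_{R\in SO(2)}\|\nabla u-R\|_{3/2}\le C\|\dist(\nabla u,SO(2))\|_{3/2}$ (see \cite{FJM,Rig}). We also use its linear analogue in $L^2$, Korn's inequality.
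\item There are at most $C^m$ connected maps of genus at most one with $m$ edges.
\end{itemize}

\section{A reference energy}\label{sec:ref}

\subsection{Triangulations and smoothing}
Let $\T$ be a flat torus. A \emph{configuration} is an oriented triangulated torus $\cT$ with a map $x:\cT\to\T$ that is affine on triangles and homotopic to an orientation-preserving homeomorphism. Loops and multiple edges are allowed. We call vertices \emph{sites} and edges \emph{bonds}. We sum over $\cT$ and integrate over the positions of the sites, with the usual symmetry factors.

A configuration is \emph{physical} if all triangles are positively oriented, the angles at each site sum to $2\pi$, the two angles opposite each bond sum to less than $\pi$, and all bonds have length at least $D$. Then $x$ is a covering of degree one and $\cT$ is the Delaunay triangulation. So, up to null sets, physical configurations are the non-empty packings.

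Let the $\xi_i$ be independent, with density proportional to $(1-|\xi|^2/w^2)_+^{N^2}$. Give $(\cT,x)$ the \emph{true weight}
\[
z^{|V|}\,\mathbb P(x-\xi\text{ is physical}).
\]
This does not change the partition function.

Let $\Lambda$ be the unit triangular lattice. An oriented bond $b=(i,j)$ has direction $e_b$, and we write $dv_b=v_j-v_i$. A graph ball $B(i,\rho)$ in $\cT$ is \emph{standard} if it is isomorphic to a ball in $\Lambda$. On standard regions we define the energy for all $1$-forms $X=(X_b)$, closed or not. An actual configuration has $X=dx$.

The \emph{gap} $s_b$ equals $|X_b|-D$ when $|X_b|\ge D/2$. Extend it to a smooth radial function of $X_b$, nondecreasing in $|X_b|$, with Hessian $O(1/D)$. For a triangle put $q_\tau=\frac13\sum_{b\in\tau}e_bX_b$ (complex products), the discrete $\bar\partial$ derivative. A bond is \emph{tight} if $s_b<2w$. For a set $E$ of bonds let
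\[
p_E(s)=\mathbb P(e_b\cdot d\xi_b\le s_b\text{ for all }b\in E).
\]
This function is log-concave and nondecreasing. It factors over connected clusters of tight bonds.

\begin{fact}\label{fact:density}
Let $h$ be log-concave on $\R^m$ and let $\pi:\R^m\to\R^j$ be linear, $j\le3$. Suppose $h\ge e^{-K}\sup h$ on a set whose image under $\pi$ contains a ball of radius $\eta$. Then the push-forward of $h$ has density at most $(C(m+K)/\eta)^j\int h$.
\end{fact}
\begin{proof}
Contract a fibre of $\pi$ by the factor $1-\frac1{2(m+K)}$ towards a point of the set. Its mass changes by at most a constant factor. The resulting fibres lie over a ball of radius $\eta/(2(m+K))$.
\end{proof}

\begin{lemma}\label{lem:cluster}
Let $E$ be connected with fewer than $N$ bonds. Suppose some $\xi$ with all $|\xi_i|\le w/2$ violates no constraint in $E$ by more than $10w/N^2$. Then the derivatives of $\log p_E$ of order $0\le j\le3$ are at most $N^Cw^{-j}$, and $p_E^{c/N^3}$ is concave.
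\end{lemma}
\begin{proof}
Adding a contraction of the cluster at rate $w/(4N)$ to $\xi$ gives a point with $|\xi_i|\le3w/4$ and slack $w/(8N)$. This bounds $p_E$ from below and provides the ball for Fact~\ref{fact:density}.

Derivatives in distinct gaps are integrals over faces. Any three of the forms $e_b\cdot d\xi_b$ are independent, so a repeated derivative can be moved to the other constraints and to the density by translating $\xi$. Differentiating the density lowers its exponent by at most $3$ at up to three sites. By contraction towards the interior point, this changes the integral by a factor of at most $N^C$. Now apply Fact~\ref{fact:density}. Concavity follows from \cite{BL}.
\end{proof}

\subsection{Definition of the energy}
Fix a large constant $g_0$ and a small constant $\sigma_0$. A \emph{witness} is a connected set $T$ of bonds of one of three kinds:
\begin{enumerate}
\item[(a)] $|T|=N$ and $\sum_T(s_b-4)_+\ge g_0N$;
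\item[(b)] $|T|=N$ and $\sum_T(1-s_b/\sigma_0)_+\ge10^{-4}N$;
\item[(c)] $|T|<N$, its bonds are tight, and no $\xi$ with all $|\xi_i|\le w/2$ satisfies its constraints.
\end{enumerate}
For a site $i$, take the maximum of $0$ and the three convex functions
\[
\max_T\frac{\sum_T(s_b-4)_+-g_0N}{\sqrt N},\quad
\max_T\frac{\sum_T(1-s_b/\sigma_0)_+-10^{-4}N}{\sqrt N},\quad
\frac{N^2}w\min_{|\xi_j|\le w/2}\max_b\,(e_b\cdot d\xi_b-s_b).
\]
Here $b$ and the connected $N$-sets $T$ lie in $B(i,r)$. Mollify this maximum, with error at most $1/4$, and add $\sum_b\eta_i(b)\langle s_b\rangle$. Call the result $\Theta_i(s)$. The function $\langle s\rangle$ is smooth and convex, equals $s^2$ for $|s|\le\sqrt D$, and has slope $O(\sqrt D)$ and bounded second derivative. The weight $\eta_i$ is $N^{-10}$ on $B(i,r)$, is $M^{-2}$ on the rest of $B(i,4r)$, and vanishes elsewhere.

Order the bonds within distance $N$ of $b$ uniformly at random, and let $E$ be the set of those before $b$. Let $g_b$ be the mean of $-\log(p_{E\cup b}/p_E)$, and put $g_i=\frac12\sum_{b\ni i}g_b$. On a tight cluster $E$ with fewer than $N$ bonds, the $g_b$ sum to $-\log p_E$.

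Choose three smooth functions. The cutoff $\chi$ is $1$ on $(-\infty,6]$ and $0$ on $[7,\infty)$. The convex function $\varphi$ vanishes on $(-\infty,1]$, has slope $1/M$ on $[2,4]$, and has slope $M$ on $[5,\infty)$. The convex function $\vartheta$ vanishes on $[0,1]$ and has slope $1$ on $[2,\infty)$. Define
\begin{gather*}
G(s;y)=\sum_i\big[\chi(\Theta_i)g_i+\varphi(\Theta_i+y_i)\big],\qquad
y_i^0=\sum_{\tau\subset B(i,r)}\vartheta(|q_\tau|/D^{1/4}),\\
S_\tau=D\,\vartheta\Big(\frac{100}D\Big(|q_\tau|^2+\sum_{b\in\tau}\langle s_b\rangle\Big)\Big).
\end{gather*}
We always have $y_i\ge0$. A site is \emph{active} if $\Theta_i+y_i\ge2$.

\begin{lemma}\label{lem:G}
The function $G$ is convex in $(s,y)$, with second derivatives $\lesssim1$. Its Hessian, in a direction whose $s$-component is $h$, is at least
\begin{equation}\label{eq:G}
\sum_E(-\log p_E)''(h,h)+M^{-3}\sum_b h_b^2 .
\end{equation}
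The first sum is over tight clusters whose sites all have $\Theta_i\le6$. The second is over bonds with $|s_b|\le\sqrt D$ within distance $4r$ of an active site.
\end{lemma}
\begin{proof}
A term $\chi(\Theta_i)g_i$ that does not belong to the first sum either vanishes or lies within distance $N$ of a site $j$ with $\Theta_j>6$. By Lemma~\ref{lem:cluster} its Hessian is at most $N^Cw^{-C}$, on bonds of $B(j,r)$ with bounded gaps, apart from the negligible part with weight $M^{-2}$. Half of the convexity $M\eta_j\langle\cdot\rangle''$ dominates this. The other half gives the second sum.
\end{proof}

A site is \emph{good} if $B(i,5r)$ is standard, contains only positively oriented triangles, and meets no witness. Otherwise it is \emph{bad}. The terms $\varphi$ and $S$ vanish at good sites.

Define $g_i^D$ like $g_i$, but with the constraints $|X_b-d\xi_b|\ge D$. Where $\Theta_i+y_i^0\le2$, these constraints lie between the linear ones shifted by $\pm N^C/D$. The proof of Lemma~\ref{lem:cluster} then shows that $g_i^D-g_i$ is at most $\delta$ and has third derivatives $\lesssim1$ in $x$. By interpolation its $C^2$ norm is at most $\delta$. Let $k_i$ be this difference, cut off smoothly between $\Theta_i+y_i^0=1$ and $2$. Here and below, a function of closed forms on a ball is extended to all forms by orthogonal projection. The \emph{reference energy} is
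\[
H_0=G(s;y^0)+\sum_\tau S_\tau+\sum_ik_i ,
\]
where we sum over the terms whose $5r$-ball is standard. It is invariant under Euclidean motions and under the symmetries of $\Lambda$. Given \emph{offsets} $t_b$, we write $H_0(X,t)$ for the energy with $G(s+t;y^0)$ in place of $G(s;y^0)$.

Join bad sites at distance at most $20r$ into \emph{bad components}. Away from them, the only constraints that $\xi$ can violate belong to small tight clusters. Hence
\begin{equation}\label{eq:factor}
\mathbb P(x-\xi\text{ is physical})=e^{-H_0}\prod_{\text{bad components }B}\rho_B ,
\end{equation}
where $\rho_B\ge0$ depends only on the configuration within $10r$ of $B$. A component is \emph{true} if we retain its factor $\rho_B$. Otherwise it carries the reference weight. Components containing a site with a non-standard $5r$-ball will always be true.

\subsection{The cost of bad components}
We compare with the lattice of spacing $D+g$, where $|g|\lesssim1$ is chosen later. Its triangles have area $a_0$. The \emph{strain} of a triangle is
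\[
\st(\tau)=\dist\big(\nabla x,(D+g)SO(2)\big)+(|\area\tau|/D-D)_+ ,
\]
where areas are signed. The first lemma treats large distortions.

\begin{lemma}\label{lem:hole}
Let $1\le PD\le2$ and consider a configuration of non-zero weight. Let $\cK$ be a set of triangles containing all triangles of true components that have a side longer than $1.005D$. Put $\mathcal P_\tau=0$ if $\tau$ meets a true component. Otherwise let $\mathcal P_\tau$ be $S_\tau$ plus one sixth of the term $\varphi$ at one vertex. Then
\[
\sum_{\tau\in\cK}\big(P(\area\tau-a_0)+\mathcal P_\tau\big)\ge c\sum_{\tau\in\cK}\st(\tau)-N^*|\cK| .
\]
\end{lemma}
\begin{proof}
On true components we may pass to positions within $w$ that satisfy the physical constraints. For sides $l_j$ and opposite angles $\alpha_j$,
\[
\area\tau-\tfrac{\sqrt3}4D^2=\tfrac{D^2}4\Big(\sum\cot\alpha_j-\sqrt3\Big)+\tfrac14\sum(l_j^2-D^2)\cot\alpha_j .
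\]
The first term is nonnegative. If all $l_j\le1.01D$, the second is at least $cD\sum(l_j-D)$.

Call the remaining triangles distorted. A side opposite an obtuse angle is shared by two distorted triangles, and its two terms have nonnegative sum by the Delaunay condition. For a distorted triangle, either its first term, or the pair of terms of its longest side, or the first term of a neighbour is at least $cD^2$. So the total excess area of the distorted triangles is at least $c\sum(\area\tau+D^2\sum\cot\alpha_j)$. This dominates $cD\sum\st(\tau)$, because $\sum l_j^2=4\area\tau\sum\cot\alpha_j$.

For the other triangles use $\area\tau=\sum|X_b|^2/(4\sqrt3)-\frac{\sqrt3}2|q_\tau|^2$. The term $\varphi$ dominates any constant multiple of $\sum|s_b|$, up to $N^*$. Finally, either $|q_\tau|\le C\sum|s_b|$ or $|q_\tau|\ge D/4$, and $S_\tau\ge|q_\tau|^2$ once $|q_\tau|\ge\sqrt D$.
\end{proof}

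The second lemma treats mild defects, by changing the offsets. Let $H_\Omega$ consist of the terms of $H_0$ based in a set $\Omega$ of sites with standard $10r$-balls.

\begin{lemma}\label{lem:repair}
Select some bad components, including all true ones, and suppose their strains are at most $D^{1/10}$ within $10r$ of $\Omega$. One can assign to the configuration a \emph{record}, consisting of \emph{steps} with distinct base bonds and integer offsets $t$, with the following properties.
\begin{enumerate}
\item Each selected site is within $10r$ of a base bond or of $\Omega^c$. Each step sets offsets within $2N$ of its base, with $|t_b|\le|s_b|+3$. For the gaps $s+t$, the selected components have no witness within $5r$ of $\Omega$.
\item On integrating over configurations with a given record, the weight coming from $\Omega$ may be replaced by
$e^{N^*|\partial\Omega|}e^{-H_\Omega(X,t)}\prod\pi(\mathrm{step})$, with $\pi\le1$. In doing so, the domain of integration is enlarged by moving at most $N$ sites per step by at most $1/2$.
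\item For each base bond, $\sum_{\mathrm{steps}}\pi\cdot\exp\sum_b(2t_b^+-t_b^-/8)\le e^{-2N}$.
\end{enumerate}
\end{lemma}
\begin{proof}
While such a witness exists for $s+t$, pick one, of kind (a) or (b) if possible. For every bond within distance $2$ of it that has not been reset, choose $t_b$ with $s_b+t_b\in[2,3)$. This creates no witness, and (1) follows.

At the end, $e^{-H_\Omega(X,t)}$ near the selected components is the product of $p_E$ over the remaining tight clusters, up to a factor $e^\delta$ per step. The true weight is at most this product, since we may drop constraints. A witness of kind (c) gives an additional independent factor $e^{-cN^2}$, as it forces some $|\xi_i|\ge w/4$. The reference weight obeys the same bound, except near sites with $\Theta_i>6$. At such sites $\varphi$ exceeds, by a large power of $N$, both the nearby terms $g_j$ and $3\sum t_b^+$. Steps near them therefore satisfy (3). For the other steps all gaps are at least $-2w$, so $t_b\le3$.

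For a witness of kind (b), choose $cN$ non-adjacent sites, each on a bond with gap in $[-2w,\sigma_0]$. Given the other positions and the offsets, each such site lies in a set of area $O(\sigma_0)$. Moving it by at most $1/2$ keeps its shifted gaps in $[1,4]$ and changes the energy by $O(1)$. Averaging over these moves gives a factor $(C\sigma_0)^{cN}$.

For kind (a) we have $\sum t_b^-\ge g_0N$. There are $C^N$ choices for the sets in a step, and each of its $O(N)$ offsets contributes a bounded factor to the sum in (3). Taking $g_0$ large and $\sigma_0$ small finishes the proof.
\end{proof}

\section{Removing defects scale by scale}\label{sec:scheme}

Put $L_k=10^{5k}\lceil D\rceil$ and $\tau_0=N/2$. Let $\tau_{k+1}=\frac32\tau_k$ until the first index $k_0$ with $\tau_{k_0}\ge A^5$, and let $\tau_{k+1}=\tau_k+N$ afterwards. Then $k_0=O(\log N)$, and $\log L_k=o(\tau_k)$ uniformly in $k$. Set $A_k=A^{6+k_0-k}$ for $k<k_0$ and $A_k=A^2$ for $k\ge k_0$.

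For a standard region $U$ of size $\rho$, define the \emph{amplitude}
\[
\amp(U)=\min_{R}\ \max_{\Delta\subset U}\Big(\frac{\operatorname{side}\Delta}\rho\Big)^{1/3}\Big|\frac1{|\Delta|}\sum_{i\in\Delta}(x_i-R_i)\Big| .
\]
Here $\Delta$ ranges over lattice rhombi, and $R$ over orientation-preserving rigid embeddings of $(D+g)\Lambda$. At level $k$ we use the spacing $g=g^{(k)}$ of Lemma~\ref{lem:bulk} below. We write $\amp(i,\rho)$ when $U=B(i,\rho)$.

We construct exact representations of the partition function. At level $k$, the weight of a configuration with \emph{marks} is $z^{|V|}e^{-H_k}$ times signed local factors attached to the marks.

At level $0$, write $\rho_B=1+(\rho_B-1)$ in \eqref{eq:factor} and expand, except for components that are always true. The sites of the components that retain a factor are the \emph{primary marks}. The factor includes the indicator that $B$ is a bad component. Away from the marks, $x$ is unconstrained.

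Step $k$ leads from level $k$ to level $k+1$. Put $L=L_k$, and join marks at distance at most $100L$ into \emph{groups}. A \emph{frame} for a group $\gamma$ identifies its $50L$-neighbourhood with its $50L$-neighbourhood in the following triangulation: take $\Lambda$, and replace the hexagon of radius $L$ by a triangulated disk $\ff$ that contains $\gamma$ and lies within $5L$ of it. A group is \emph{neutral} if it has a frame. The number $\nu(\ff)$ of frames depends only on the marked disk $\ff$.

For a frame, let $U$ be the annulus with radii $3L/2$ and $12L$. Let $\chi_k(x)\in[0,1]$ be a Euclidean-invariant smooth cutoff that is $1$ if $\amp(U)\le A_k$ and $0$ if $\amp(U)\ge2A_k$. Its derivatives are at most $L^C$. Split the weight of each neutral group according to
\[
1=\Big(1-\frac1{\nu(\ff)}\sum_{\text{frames}}\chi_k\Big)+\frac1{\nu(\ff)}\sum_{\text{frames}}\chi_k .
\]
The first part remains as a factor of the group. In the second part, replace $\ff$ by the standard hexagon and place a \emph{$k$-token} of type $\ff$ at its centre, with weight
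\[
W_\ff(x)=\frac1{\nu(\ff)}\,
\frac{\int\chi_k\cdot(\text{level-$k$ weight with the marked disk }\ff)}{\int(\text{level-$k$ weight with the unmarked hexagon})}.
\]
Both integrals are over the sites inside the hexagon of radius $10L$. All earlier terms have range at most $200L_{k-1}$. So $W_\ff$ depends only on $x$ between radii $10L$ and $12L$, and the replacement preserves the partition function.

Two tokens, or a token and an older mark, \emph{conflict} if reinserting the disks is impossible or brings their marks within distance $100L$. The sets of tokens produced above are exactly the sets with no conflict. Now put
\[
H_{k+1}=H_k-\sum\log(1+W_\ff),
\]
where the sum is over all possible placements of tokens. Dividing the sum over conflict-free sets by $\prod(1+W_\ff)$ gives
\[
\sum_Yc(Y)\prod_{Y}\frac{W_\ff}{1+W_\ff},\qquad c(Y)=\sum_{Y'\subset Y\text{ conflict-free}}(-1)^{|Y\setminus Y'|}.
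\]
The coefficient $c(Y)$ factors over conflict components and satisfies $|c(Y)|\le2^{|Y|}$. It vanishes if some token of $Y$ has no conflict. The centres of the tokens of $Y$ become marks. This completes step $k$.

In a level-$k$ configuration of non-zero weight, the following hold for each $j<k$.
\begin{enumerate}
\item[(M1)] Each $j$-token is within $200L_j$ of another $j$-token or of an older mark.
\item[(M2)] Each neutral group of step $j$ has a frame with $\amp(U)>A_j$. Comparing rigid motions along a chain of balls, that annulus contains a site $i$ with $\amp(i,L_j/100)\ge cA_j$.
\end{enumerate}

\begin{prop}\label{pr:main}
For every $k$ and every $x$, the sum over $\ff$ of $|W_\ff|$ and of the norms of its first two derivatives is at most $e^{-1.1\tau_k}$.
\end{prop}

We argue by induction. Until the end of Section~\ref{sec:induct}, $k$ is fixed and the proposition is assumed for all $j<k$. We call the $k_i$ and the terms $\log(1+W_\ff)$ \emph{small terms}.

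\section{Convexity of the reference energy}\label{sec:convex}

We need estimates that are uniform over a class of lattice models.

\begin{defn}
A \emph{model} has a set $\Omega$ of sites with standard $10r$-balls, and a field $v$ on the $4r$-neighbourhood of $\Omega$. The field is a section of a flat unitary line bundle, so locally it is a complex function up to a constant phase. Put $X=X^0+dv$, where the fixed form $X^0$ has circulation at most $D^{1/10}$ around each triangle. The energy is
\[
H=G(s+t;y)+\sum S_\tau+(\text{some small terms})+\sum_\alpha\mu_\alpha|m_\alpha(v)-c_\alpha|^2+\kappa\sum_{b\in J}\sqrt{1+(s_b+t_b)^2},
\]
with $|t_b|\le D^{1/5}$, $\kappa=A^{-2/3}$ and $\mu_\alpha\in[0,1]$. A \emph{pin} $m_\alpha$ is the average over a convex set with diameter and inradius comparable to $\ell_\alpha$. These supports have bounded overlap. We take
\[
y_i=y_i^0+y_i^{\rm ext}+\sum_{\alpha:\ \dist(i,\operatorname{supp}m_\alpha)\le r}\mu_\alpha\,\vartheta(|m_\alpha-c_\alpha|/\ell_\alpha)
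\]
with constants $y_i^{\rm ext}\in[0,3]$, and call $i$ \emph{forced} if $y_i^{\rm ext}=3$.

Sites within $10r$ of $\partial\Omega$ must carry their own pin of weight one. Sites within $10r$ of a pin with $\ell_\alpha<\ell_0$ must be forced. The field may be prescribed on a set bordered by a band of forced sites, or on the inside or outside of lattice hexagons with sides at least $D$.
\end{defn}

The last sum in $y_i$ ensures that a pin exerts only a small force at a site that is not active. We write $\E$ for expectation under the law proportional to $e^{-H}$, and set
\[
\|U\|^2=\sum|dU_b|^2+\sum\mu_\alpha|m_\alpha(U)|^2,
\]
with dual norm $\|\cdot\|_*$.

Consider a vector field $U=U(v)$ and fixed variations $a$ of $X^0$ and $t'$ of $t$. Let $h_b$ be the resulting variation of $s_b+t_b$. Put $\Sigma^2=\sum|a_b|^2+\sum(t'_b)^2$ and
\[
\cE(U,a,t')=\E\big[H''(U,a,t')+|\nabla_vU|_{\rm HS}^2\big].
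\]

\begin{prop}\label{pr:convex}
In every model, $\cE(U,0,0)\gtrsim\E\|U\|^2$. Suppose also that no values are prescribed and that $J$ contains the $r$-neighbourhood of the support of $t'$. Then $\E\|U\|^2\lesssim\cE+\Sigma^2$, and
\begin{equation}\label{eq:convex}
\E\Big[\sum_{|s_b|\le\sqrt D/2}h_b^2+\sum\mu_\alpha|m_\alpha(U)|^2\Big]\lesssim\kappa^{-1}(\cE+\delta\Sigma^2)+{\sum}'|\operatorname{curl}a|^2 .
\end{equation}
The last sum is over triangles within $r$ of a bond outside $J$. If $J$ is empty, the factor $\kappa^{-1}$ may be omitted.
\end{prop}

The main point is a local estimate, which says that rare contacts are enough to make the lattice rigid.

\begin{lemma}\label{lem:capacity}
Let $a=t'=0$ near $b$, and condition on the field outside $B(b,r/2)$. Let $\mathcal D$ be the expectation of the part of \eqref{eq:G} within $B(b,r)$, plus that of $\sum_{j\in B(b,r)}|\nabla_vU_j|^2$. Then
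\[
\E\big[h_b^2;\,|s_b|\le\sqrt D/2\big]\lesssim\mathcal D+\delta\,\E\sum_{B(b,r)}|dU|^2 .
\]
\end{lemma}
\begin{proof}
In this proof gaps include the offsets. Call a configuration \emph{calm} if no site within $2r$ of $b$ is active. In a calm configuration the gaps in the box are $O(N)$ and the triangles are positively oriented. So any two calm configurations differ by at most $N^C$. Their bond directions are within $\delta$ of those of a fixed rigid lattice, again denoted $e_{b'}$, and their gaps are affine in $v$ up to $\delta$. Apart from the terms $-\log p_E$, the force on a site of the box is then at most $w$, by the choice of $M$, $\ell_0$ and $A$.

Off the calm set, $H$ is uniformly convex in the box, by Lemma~\ref{lem:G}, the terms $S_\tau$, and Korn's inequality \eqref{eq:korn} below. So $H$ is a bounded perturbation of a function with Hessian $\gtrsim1$, and the conditional law has Poincar\'e constant $\lesssim1$. We may therefore replace $U$ by its mean $\bar U$. Put $\bar h_{b'}=e_{b'}\cdot d\bar U_{b'}$.

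Off the calm set, \eqref{eq:G} bounds $h_b^2$ directly. This finishes the proof if $\mathbb P(\text{calm})\le1/D$. Otherwise, by concentration, $v$ is within $N^*$ of the calm set with probability $1-1/D$, and it suffices to bound $\bar h_b^2$. Now \eqref{eq:G} finishes the proof unless $\mathbb P(\text{not calm})$ is smaller than a large negative power of $N$. In that case all contributions of this event below are negligible, by Cauchy--Schwarz. We assume this from now on.

\emph{Step 1: contacts are simple.} Let $d^*$ be the path metric in which bonds with gap below $\sigma_0/2$ have length $0$ and other bonds have length $1$. In a calm configuration, $d^*$ is comparable to graph distance at scales above $CN$. Displace the free sites by a dilation of rate $N^{-5}$, multiplied by a cutoff that is a function of $d^*$. If prescribed sites are present, add a translation away from them of size $CrN^{-5}$ before applying the cutoff.

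This closes no small gap, and it makes all variable gaps in $B(b,r/3)$ at least $N^{-5}$. The contraction argument of Fact~\ref{fact:density} now shows that two variable gaps in $B(b,r/3)$ are tight together with probability at most $N^Cw^2$. Wall forces are at most $N^C/w$, so this event contributes at most $N^Cw$ to a mean force.

Let $f_{b'}$ be the mean wall force on $b'$, on the event that it is the only tight variable gap. By the concavity in Lemma~\ref{lem:cluster}, the second derivative of $-\log p_E$ in that gap is at least $cN^{-3}$ times the square of the first. Hence $\sum f_{b'}^2\bar h_{b'}^2$, over the bonds of $B(b,r/4)$, obeys the bound of the lemma.

\emph{Step 2: many bonds carry force.} Let $N_1$ be a large constant. A free site is \emph{rough} if it touches a connected set $T$ of at most $N_1$ bonds with
\begin{equation}\label{eq:rough}
\sum_T\Big(\frac{(s-4)_+}{10^4g_0}+\mathbf 1\{s<\sigma_0/2\}\Big)\ge\frac{|T|}{10}.
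\end{equation}
Sites within $N_1$ of a corner of the prescribed set are also called rough. Near a site $i$ that is not rough, gaps are at most $Cg_0$. Moreover $d^*(i,\cdot)$ is at least $0.9$ times graph distance, up to distance $N_1/2$.

Take lattice coordinates $\zeta$ centred at $i$, and displace the free sites by $K\zeta$ times a cutoff that is logarithmic in $d^*$ between $\rho$ and $\rho^2$. Choose $K$, then $\rho$, then $N_1$ to be large constants. Small gaps do not decrease. The other gaps decrease by at most $CK/\log\rho<\sigma_0/4$. The gaps at $i$ become $(1\pm0.01)K$, and $H$ increases by $O(1)$. We can now close any chosen bond at $i$, and no other, by moving $i$ along it.

If a prescribed side is within distance $2\rho^2$, first replace $\rho$ by $2\rho^2$. Then replace $\zeta$ by $\zeta+(3\rho+(|\zeta_\parallel|-\rho)_+)\,e_\perp$, where $e_\perp$ is the normal pointing away from the side. This field opens every bond with a free end. A bond from $i$ to the side is closed by moving $i$ by $K/2$ along the side and then towards it.

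These moves come from a bounded family of translations, followed by motion along a line. Integrating the force along that line gives
\[
f_{b'}\ge c\,\mathbb P(i\text{ is not rough})-N^Cw\qquad\text{for every bond $b'$ at $i$.}
\]

\emph{Step 3: a rigid ring.} In a calm configuration, no chain of rough sites with steps at most $2$ crosses the annulus with radii $r/8$ and $r/4$. Otherwise take a shortest chain of sets $T$ crossing a third of it and avoiding any corner. Only consecutive sets of this chain overlap. After adding connecting bonds we get a connected set of size at least $cr$, on which the summand in \eqref{eq:rough} has mean at least $1/60$. A connected set of size $m\ge N$ is covered by $3m/N$ connected sets of size $N$. This contradicts calmness.

By planar duality, $b$ is surrounded by an edge-connected circuit of triangles with no rough site. By a union bound, there is a \emph{fixed} circuit on which each free site is non-rough with probability at least $r^{-3}$. Its variable bonds have $f_{b'}\ge cr^{-3}$. So on this ring $\bar U$ equals an infinitesimal rigid motion $R$, up to an admissible error. If the prescribed set enters the inside of the ring, it shares a bond with the ring, and we may take $R=0$.

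\emph{Step 4: inside the ring.} Let $V=\bar U-R$ inside the ring and $V=0$ elsewhere, and fix a calm $v^0$. Integration by parts gives
\[
|V|^2=\E\big[(V\cdot(v-v^0))(V\cdot\nabla H)\big]\le N^C|V|\Big(\sum f_{b'}|e_{b'}\cdot dV_{b'}|+N^Cw|V|\Big).
\]
The last term is absorbed, by the choice of $w$. Steps 1 and 3 bound the sum. This bounds $|V|$, and hence $\bar h_b$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:convex}]
Derivatives of $H$ in a gap are $\lesssim\sqrt D$, and gaps have curvature $O(1/D)$. So the only negative part of $H''$, small terms included, is $-\delta\sum|dU+a|^2$. The total signed area of $U$ depends only on its boundary values. This gives
\begin{equation}\label{eq:korn}
\sum|dU_b|^2\le C\sum|q_\tau(dU)|^2+C\sum_{i\text{ near }\partial\Omega}|U_i|^2 .
\end{equation}
If the argument of $\vartheta$ in $S_\tau$ is at least $2$, then $S_\tau''$ controls $|q_\tau(dU+a)|^2$. Otherwise the triangle is nearly rigid and has gaps below $\sqrt D/2$, so $q_\tau(dU)$ is controlled by its three $h_b$ and by $a,t'$. Summing Lemma~\ref{lem:capacity} over $b$ proves the first claim.

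For the other claims, bonds of $J$ are controlled by the $\kappa$-term when their shifted gap is $O(N)$, and by Lemma~\ref{lem:G} otherwise. Near any other bond, write $a$ as an exact form plus an error $\lesssim|\operatorname{curl}a|$, and absorb the exact part into $U$.
\end{proof}

\subsection{Couplings}
Call a weight $\omega>0$ \emph{admissible} if $\omega_i/\omega_j\le(D+\dist(i,j))^{50}$, and if the following holds wherever $\omega$ is not locally constant. There is a local scale $\ell$ such that all nearby pins have scale comparable to $\ell$, some pin of weight one lies within $C\ell$, and $|d\log\omega|\le1/(n_0\ell)$.

\begin{lemma}\label{lem:transport}
Every model satisfies $\operatorname{Var}F\lesssim\E\|\nabla F\|_*^2$. For a path $H_\theta$ of models and an admissible $\omega$, the fields at its ends can be coupled so that
\[
\big(\E\|\omega(v^1-v^0)\|^2\big)^{1/2}\lesssim\int_0^1\big(\E_\theta\|\omega\nabla\partial_\theta H\|_*^2\big)^{1/2}d\theta .
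\]
On the left we use only the pins present along the whole path.
\end{lemma}
\begin{proof}
Let $\mathcal L=-\Delta+\nabla H\cdot\nabla$, solve $\mathcal Lu=\E\partial_\theta H-\partial_\theta H$, and put $U=\nabla u$. This velocity field transports the laws along the path. It satisfies the Helffer--Sj\"ostrand equation $(\mathcal L+H'')U=-\nabla\partial_\theta H$, whose quadratic form is $\cE$. This gives the variance bound.

Now test the equation against $\omega^2U$. We obtain $\cE(\omega U,0,0)$ and a commutator. By the discrete Poincar\'e inequality, $\sum\omega^2|U|^2/\ell^2\le C\|\omega U\|^2$, where the sum is over the region in which $\omega$ varies. So the commutator is $\lesssim n_0^{-1}\E\|\omega U\|^2$. The small terms of step $j$ contribute $L_j^Ce^{-\tau_j}$ times the same norm. Both are absorbed when $n_0$ is large. Integrate the velocity.
\end{proof}

We often add pins or force sites. If $H_\theta\ge H_0$, Jensen's inequality gives
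\begin{equation}\label{eq:jensen}
\E_\theta(H_\theta-H_0)\le\E_0(H_\theta-H_0).
\end{equation}
A pin contributes $\lesssim|m_\alpha-c_\alpha|^2$ to $H$ and $\lesssim|m_\alpha-c_\alpha|$ to the dual norm of its gradient. Both bounds include its effect on $y$. So \eqref{eq:jensen} bounds the integrand in Lemma~\ref{lem:transport} in terms of the initial law, with at worst an integrable factor $\theta^{-1/2}$.

\subsection{The bulk}
Fix a periodic lattice with a huge side length, the same for all the finitely many levels in use. The \emph{bulk} is the model with energy $H_k$ on it, with $X^0=(D+g)e$ and $v$ taken modulo constants. Let $f(g)$ be minus its log-partition function per site.

One pin of scale $\ell\ge\ell_0$ may be used to fix the constant. This changes the law of $dv$ by at most $e^{-\ell^2/2}$ in total variation. We ignore this change, since all relevant moments are polynomial in $\ell$.

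\begin{lemma}\label{lem:bulk}
There is $g=g^{(k)}$ with $|g|\lesssim1$ such that, with $F=-f'(g)/3$ and $P=\sqrt3F/(D+g)$,
\begin{equation}\label{eq:tune}
\log z-f(g)=2Pa_0 .
\end{equation}
Moreover $|F-2/3|\le\delta$, and $|g^{(k)}-g^{(j)}|\le1/L_j$ for $j<k$. In the bulk, $\E\,\partial_{X_b}H=-Fe_b$ and $\E\,\partial_{t_b}H=-F'$, where $|F'-F|\le\delta$.
\end{lemma}
\begin{proof}
By symmetry $\E\,dv=0$, and so $\E|dv_b|^2\lesssim1$. This gives $|f(2)|,|f'(2)|\lesssim1$. The second derivative of the total free energy is $\cE(U,e,0)$, where $U$ is the velocity field above. Since $\sum e_b\cdot dU_b=0$, the average of the $h_b$ in \eqref{eq:convex} is $1\pm\delta$. Thus $f''\gtrsim1$ for $|g|\le D^{1/10}$.

Equation \eqref{eq:tune} reads $D=f-(D+g)f'/2$. Its right side decreases at rate $\gtrsim D$, which gives the solution and the value of $F$. By Lemma~\ref{lem:transport}, step $j$ changes $f$ and $f'$ by at most $L_j^Ce^{-\tau_j}$. The last statements follow from symmetry and the bound on $dv$.
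\end{proof}

\section{The free energy of an unstrained region}\label{sec:free}

Let $\ell\ge1$ be a $1/n$-Lipschitz function on the sites of a triangulation. Let $\Omega$ be a set of sites such that $B(i,n\ell(i)/20)$ is standard for $i\in\Omega$, and $\ell=1$ within distance $n/2$ of $\Omega^c$.

Partition the sites into the Voronoi \emph{cells} $Q$ of a net with local spacing comparable to $\ell$. Cells are single sites where $\ell=1$. Write $\ell_Q$ for the size of $Q$. Let $m_Q$ be the average over the sites of $Q$ at distance at least $\lfloor\eps\ell_Q\rfloor$ from its boundary, where $\eps$ is a small constant. Let $\#$ be the number of cells plus the number of triangles not contained in $\Omega$.

The \emph{unstrained model} has $X=(D+g)e+dv$ in every lattice chart. When the chart changes, $v$ is multiplied by the same sixth root of unity as $e$. It has the pins $|m_Q(v)|^2$, and sites with $\ell\le C\ell_0$ are forced. It contains the $k_i$, and the small terms of step $j$ centred where $\ell\ge L_j$. Let $\nu_b\in\{0,\frac12,1\}$ be half the number of triangles in $\Omega$ that contain $b$.

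\begin{prop}\label{pr:free}
The unstrained model satisfies $|\log Z+f|\Omega||\lesssim\#$. Put $\epsilon_b=\E\,\partial_{t_b}H+F'\nu_b$. For every cell $Q$ and every fixed field $V$,
\begin{gather}
\|\epsilon\|_{\ell^2(Q)}\lesssim1,\qquad\|\E\,\partial_XH-(\epsilon-F\nu)e\|_{\ell^2(Q)}\le\delta,\label{eq:force}\\
\Big|\sum\epsilon_b\,e_b\cdot dV_b\Big|\lesssim\sqrt\#\,\Big(\Big(\sum|m_Q(V)|^2\Big)^{1/2}+\delta\|V\|\Big).\label{eq:equil}
\end{gather}
\end{prop}

We deform the model into a product measure. Let $h$ decrease through powers of two. At stage $h$, construct an $h$-net of $\{\ell\ge h\}$ greedily, in a uniformly random order. Continuously add pins supported on the balls of radius $\eps^2h$ around its points. Then continuously remove the previous net and the cell pins of scale above $2h$. On reaching $h\approx C\ell_0$, raise every $y_i^{\rm ext}$ to $3$. Finally, interpolate linearly from $H$ to $\sum|v_i|^2$. In this last stage the energy is pointwise uniformly convex, so Lemma~\ref{lem:transport} still applies.

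At all times the pins near a site have comparable scales. When that scale $h$ is large, their supports leave a network of corridors of width $ch$.

Say that a field is \emph{$\fa$-regular} if the following holds on each ball of radius $100(h+r)$, where $h$ is the local scale. It can be coupled with the bulk field $v^\circ$, normalized to have mean zero on the ball, so that
\[
\E\sum\big(|d(v-v^\circ)|^2+h^{-2}|v-v^\circ|^2\big)\le\fa^2 .
\]

\begin{lemma}\label{lem:compare}
Suppose two models are $\fa$-regular on a hexagon of radius $L\ge n_1h$. Suppose they agree there with a model of the deformation at scale $h$, except for small terms of range at least $L/(Cn)$. Then on the central ball they can be coupled at distance $\lesssim(h/L)^{10}(1+\fa)$.
\end{lemma}
\begin{proof}
The exceptional small terms can be removed at negligible cost by Lemma~\ref{lem:transport}. Choose a contour in the corridors, at distance about $L/2$ from the centre.

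In both models, successively add pins of scale $h'=ch/n_0,\ ch/(2n_0),\dots$, down to $C\ell_0$. Place those of scale $h'$ in the shell inside the contour at distance between $40n_0h'$ and $200n_0h'$ from it. Then force a band along the contour. If $h\le n_0^2\ell_0$, only the last operation is needed.

Regularity shows that an average over a set of size $h'$ has second moment $\lesssim(1+\fa)^2(h/h')^2$. By \eqref{eq:jensen}, the source in Lemma~\ref{lem:transport} for the operation at scale $h'$ has integrated norm $\lesssim(1+\fa)(L/h')^2$. Use a weight proportional to the twentieth power of the distance to the contour on the inside. Keep it constant outside, below distance $200n_0h'$, and between distances $ch$ and $20n_0h$. The effect on the central ball is $\lesssim(1+\fa)(h'/L)^{18}$.

Now condition on the field on and outside the contour. The two conditional laws differ only through boundary data, whose second moments are polynomially bounded in the same way. Interpolate between the two sets of data, and use the same weight once more.
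\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:free}]
We first show that every model of the deformation is $N^*$-regular. Let $\fa$ be its best constant, which is finite.

Consider a site whose hexagon of radius $n_1h$ lies in $\Omega$. Compare with the bulk carrying the same pins and forced sites on that hexagon, and one pin next to it to fix the constant. By \eqref{eq:jensen} and Lemma~\ref{lem:transport}, this model is regular on the hexagon with constant $\lesssim n_1^C$. By Lemma~\ref{lem:compare}, the constant at our site is at most $\fa/2+N^*$ when $n_1$ is large.

Near every other site all sites are forced and pinned, so $H$ is pointwise uniformly convex. The identity $\E\langle\omega^2v,\nabla H\rangle=2\sum\omega^2$, with a truncated weight $e^{-\dist/n_0}$, gives the same bound there. Hence $\fa\lesssim1$.

Along the deformation, the derivative of $\log Z$ is a sum of local expectations, one for each pin being changed or, at the end, for each site. Each is $\lesssim1$ by regularity. Run the same deformation in the bulk, with the same random order near a given cell $Q$. The two nets agree throughout the middle half of the standard ball around $Q$, except with probability $\lesssim(h/\ell_Q)^{10}$. Indeed, disagreement can only propagate along a monotone chain in the random order.

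For $h\le\ell_Q/8$, Lemma~\ref{lem:compare} now shows that corresponding expectations differ by $\lesssim(h/\ell_Q)^{10}$. There are $O(\ell_Q^2/h^2)$ of them in $Q$, so the sum over $h$ is $\lesssim1$. Larger values of $h$ contribute $\lesssim\ell_Q^{-2}$ per site in either system. The final product measures agree. This proves the estimate on $\log Z$.

The first bound in \eqref{eq:force} follows from regularity, since forces are Lipschitz. For the second, apply the same coupling to $\partial_{X_b}H-e_b\partial_{t_b}H$. Its local Lipschitz constant is $\lesssim\delta+|dv|/D^{1/4}$, and its bulk mean is $(F'-F)e_b$. Finally, \eqref{eq:equil} follows from $\E\langle\nabla H,V\rangle=0$. The mean force of each pin is $\lesssim1$, and $\sum\nu_be_b\cdot dV_b$ involves only pinned sites near $\partial\Omega$.
\end{proof}

\section{A Peierls estimate}\label{sec:peierls}

Let $\T_k=\mathbb C/(10^3L_k(D+g)\Lambda)$. Call a configuration \emph{severe} if a primary mark has degree other than $6$, or lies on a triangle of strain at least $A_0^3$.

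\begin{prop}\label{pr:peierls}
Consider level-$k$ configurations on $\T_k$, with weights divided by $e^{P|\T_k|}$.
\begin{enumerate}
\item The unmarked standard triangulation has weight at least $L_k^{-C}e^{-N^*}$.
\item Severe configurations have total absolute weight at most $L_k^Ce^{-cA_0^3}$.
\item If $k\ge k_0$, configurations with a mark have total absolute weight at most $e^{-1.2\tau_k}$.
\end{enumerate}
The upper bounds remain true with an extra factor $e^{C|V|/L_k^2}$ in the weight.
\end{prop}

Part (1) follows from Proposition~\ref{pr:free} with $\ell=L_k/n$ and from \eqref{eq:tune}, since pins only lower the weight. For the other parts, use $|\rho_B-1|\le\rho_B+1$ and bound each $j$-token, summed over its types, by $e^{-\tau_j}$.

\subsection{A coarse description}
An \emph{item} is a pair $(i,\rho)$ of a site and a scale. The \emph{initial} items are the following:
\begin{itemize}
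\item $(i,1)$ for each site of degree other than $6$;
\item $(i,1)$ for each primary mark on a triangle of strain above $A$;
\item for each $j<k$, a maximal $L_j$-separated family of the balls $(i,L_j/100)$ in (M2).
\end{itemize}
Given a set of items, put
\[
\ell(i)=\max\Big(1,\ \frac1n\min\Big(L_k,\ \min_{(i',\rho)}(\rho+\dist(i,i'))\Big)\Big).
\]
Suppose some site $i$, at distance at least $n/4$ from all items of scale at most $100$, has $\amp(i,100\ell(i))>A$. Then add the item $(i,100\ell(i))$ and repeat. All degrees are $6$ on a ball ten times larger, so the amplitude is defined by developing the ball into $\Lambda$.

When this stops, let $\Omega$ be the set of sites at distance more than $n/3$ from all items of scale at most $100$. Let $\cK$ be the set of triangles not contained in $\Omega$. For $i\in\Omega$, the local averages of $x$ on the developed ball of radius $n\ell(i)/20$ are within $N^*A\ll D$ of a rigid embedding. So this ball is standard, and Section~\ref{sec:free} applies.

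Round each $m_Q(x)$ to a unit grid. Fit a rigid embedding to the rounded values near each cell, and glue these embeddings with a partition of unity. Then add a bump in each cell to match the rounded value exactly. This gives a \emph{template} $\psi$ with $|m_Q(x-\psi)|\le1$. On cells that are single sites, $\psi$ is the rounded $x$.

For a single site, let $\beta_Q$ be $1$ plus the sum of the strains of $\psi$ on the adjacent triangles. For other cells, let it be $1$ plus the error of the rigid fit. In $\Omega$ we have $\beta_Q\le CA$, and $\psi$ has strain at most $C\beta_Q/\ell_Q$. Put $\Gamma=\sum\beta_Q$.

\begin{lemma}\label{lem:items}
Give the items from (M2) at step $j$ the cost $A_j$, and all other items the cost $A$. Their total cost is at most $C\Gamma$. If some ball of radius at most $L_k/20$ is not standard, then $\Gamma\ge cD$.
\end{lemma}
\begin{proof}
Items of scale $1$ are immediate. A site of degree other than $6$ is in a true component, and so has strain at least $cD$.

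For another item, the cells in its ball have size at most $\max(1,C\rho/n)$. Geometric rigidity and the embedding $W^{1,3/2}\subset L^6$ bound the amplitude of $\psi$ by
\begin{equation}\label{eq:rigid}
C\sum_{Q\cap B(i,\rho)\ne\emptyset}(\ell_Q/\rho)^{1/3}\beta_Q .
\end{equation}
To bound the contribution of $x-\psi$, decompose a rhombus into supports of pins, corridors and incomplete cells. Decompose the last two further into rhombi, and use the stopping rule. The contribution is at most $C+CA(\eps^{2/3}+n^{-1/3})\le A/5$. So \eqref{eq:rigid} is at least $c$ times the cost.

Cells in \eqref{eq:rigid} are counted with their multiplicity in the developed ball. If this exceeds a large constant, two copies of $i$ lie within $\rho/100$. They differ by a translation, since a rotation would produce a cone point nearby. The ball then contains $c\rho$ disjoint closed straight lattice paths. The image of each either closes up or winds around $\T_k$. In both cases $\sum\beta_Q/\ell_Q\ge cD$ along it. Summing over the paths gives $\sum\beta_Q\ge cD\rho$ without multiplicity, which is more than enough.

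Item balls of comparable scales have bounded overlap, so summing \eqref{eq:rigid} gives the first claim. For the second, if all degrees are $6$, apply \eqref{eq:rigid} to a ball twice as large as a smallest non-standard one. It has amplitude at least $cD$.
\end{proof}

Apply Lemma~\ref{lem:repair} to the marked components, and let $m$ be the number of steps. Define the \emph{gain}
\[
\cG=c\,\Gamma+Nm+N\cdot|\{\text{sites within $10r$ of }\Omega^c\}|+\sum_{j}\tau_j\cdot|\{j\text{-tokens}\}| .
\]

\subsection{The weight of one template}
\begin{lemma}\label{lem:template}
Fix the triangulation, the cells, the template, the base bonds and the sites of the tokens. The total absolute weight is at most $\exp(P|\T_k|-\cG+N^*A^{9/10}\#)$.
\end{lemma}
\begin{proof}
Use Lemma~\ref{lem:hole} on $\cK$ and Lemma~\ref{lem:repair} on $\Omega$, so that $|t_b|\le CA$. Let $J$ consist of the bonds within $r$ of the support of $t$, together with the bonds in cells of size at most $A^{1/10}$.

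Put $v=x-\psi$. Insert the pins, the forced sites and the $\kappa$-terms, and drop the small terms that the unstrained model omits. This changes the exponent by at most $N^*A^{9/10}\#+m$. Indeed, $|m_Q(v)|\le2$ after the repair, and the stopping rule bounds gaps by $CA\ell_Q^{1/3}$. It remains to bound the partition function $Z$ of the model with $X^0=d\psi$ and offsets $t$.

\emph{Step 1: rotating the frame.} Interpolate the angles of the rigid fits to get a function $\phi$, defined modulo $\pi/3$, with $|d\phi|\le CA/(D\ell^2)$. For a field $u$ of the unstrained model and $0\le\theta\le1$, put
\[
v=e^{i\theta\phi}u,\qquad X_b=e^{i\theta\phi_b}(D+g)e_b+dv_b .
\]
A change of chart multiplies $X$ by a constant phase, so these are models. At $\theta=0$ we have the unstrained model. At $\theta=1$ the field $v$ is a single-valued function.

Rotation invariance removes the leading part of $\partial_\theta H$. What remains is a sum of terms (force)$\,\times\,d\phi\times v$. There are also terms from the pins, from $q_\tau$ and from the small terms, whose expectations and gradients carry a factor $\delta$ per cell. Let $\mathfrak w$ be the coupling distance of $u$ from its law at $\theta=0$. The source in Lemma~\ref{lem:transport} is at most $\delta(\sqrt\#+\mathfrak w)$, so $\mathfrak w\le\delta\sqrt\#$ by Gronwall's inequality.

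To bound $\E\,\partial_\theta H$ on a cell of size $\ell$, expand $v$ in a cosine basis on a surrounding rhombus. By Lemma~\ref{lem:transport}, the mode $p\in\mathbb N^2$ has variance $\lesssim\ell^2/(1+|p|^2)$. The matching coefficient of (force)$\,\times\,d\phi$ has variance $\lesssim\sup|d\phi|^2$. The covariances therefore sum to $\lesssim\ell^2\sup|d\phi|\le\delta$. Regularity gives the same bound for the product of the means. So the free energy changes by at most $\#$.

\emph{Step 2: a test stress.} From now on we use the rotated frame. Put $a=d\psi-e^{i\phi}(D+g)e$, so that $|a|\le CA/\ell$ and $|\operatorname{curl}a|\le CA/\ell^2$.

For each cell that is not a single site, some bounded linear functional of the nearby $m_{Q'}$ kills infinitesimal rigid motions and detects the error of the rigid fit. By Korn's inequality and duality it has the form $V\mapsto\sum\sigma_b\,e_b\cdot dV_b$, with $\sigma$ supported nearby and bounded in $\ell^2$. On single sites take $\sigma_b=\operatorname{sign}(e_b\cdot a_b)$ when $\nu_b>0$. Sum these and multiply by a small constant. We obtain $\sigma$ with $|\sigma_b|\le1/20$ and $\|\sigma\|_{\ell^2(Q)}\le C$ that satisfies \eqref{eq:equil} and
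\begin{equation}\label{eq:test}
\sum\sigma_b\,e_b\cdot a_b+\sum_{\cK}\st(\tau)\ge c\,\Gamma-C\# .
\end{equation}

\emph{Step 3: convexity.} Add the $\kappa$-terms to the model at $\theta=1$. This raises its free energy, and moves its law by $\lesssim\kappa\sqrt{|J|}$. Let $\Phi(\theta)$ be the free energy after adding $\theta a$ to the background, with offsets $\theta t$. Put $\Sigma^2=\|a\|_2^2+\|t\|_2^2\lesssim A^2\#+A\|t\|_1$ and $o_b=e_b\cdot a_b+t_b$. By \eqref{eq:force},
\[
\Phi'(0)\ge\sum(\epsilon_b-F\nu_b)o_b-\delta\|t\|_1-\big(\delta\sqrt\#+N^*\kappa\sqrt{|J|}\big)\Sigma .
\]
For some $\theta$ we have $\Phi(1)-\Phi(0)-\Phi'(0)=\frac12\cE$, where $\cE=\cE(U,a,t)$ and $U$ is the velocity field. Since $U$ minimizes $\cE$, we have $\E\|U\|^2\lesssim\Sigma^2$. Let $Y^2$ be the left side of \eqref{eq:convex}. Then
\[
Y^2\lesssim\kappa^{-1}(\cE+\delta\Sigma^2)+A^{9/5}\# .
\]

Put $\varsigma=\epsilon-\sigma$. It satisfies \eqref{eq:equil}, and $\|\varsigma\|_{\ell^2(Q)}\lesssim1$. The quantity $o_b+e_b\cdot dU_b$ differs from $h_b\mathbf 1\{|s_b|\le\sqrt D/2\}$ by at most
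\[
CD^{-1/2}\,|X_b-(D+g)e_b|\,(|dU_b|+|a_b|+|t_b|).
\]
In the unstrained model $\E|dv_b|^2\lesssim1$, and our law is within $N^*(\sqrt\#+\sqrt{|J|}+\Sigma)$ of it. Cauchy--Schwarz and \eqref{eq:equil} give
\[
\Big|\sum\varsigma_bo_b\Big|\le N^*\sqrt\#\,Y+\delta(\#+|J|+\Sigma^2).
\]
Since $|J|\lesssim A^{1/5}\#+m$, these estimates and Proposition~\ref{pr:free} yield
\begin{equation}\label{eq:gain}
-\log Z\ge f|\Omega|-\sum(F\nu_b-\sigma_b)o_b-N^*A^{9/10}\#-A^{-1/10}(m+\|t\|_1).
\end{equation}

\emph{Step 4: area.} There are twice as many triangles as sites, and their signed areas under $\psi$ sum to $|\T_k|$. By \eqref{eq:tune},
\[
z^{|V|}e^{-f|V|}=\exp\Big(P|\T_k|-P\sum_\tau(\area\psi(\tau)-a_0)\Big).
\]
The triangles in $\Omega$ contribute $F\sum\nu_be_b\cdot a_b\pm\delta\#$ to the subtracted sum. This cancels the corresponding term of \eqref{eq:gain}. Lemma~\ref{lem:hole} and \eqref{eq:test} then give the factor $e^{-c\Gamma}$.

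Where $\nu_b>0$, the coefficient of $t_b$ lies in $[1/4,1]$, so Lemma~\ref{lem:repair}(3) sums the records. Steps within $10r$ of $\Omega^c$ have at most $e^{N^*\#}$ records in total, since each offset takes $O(A)$ values. The third term of $\cG$ is $\lesssim\#$.
\end{proof}

\subsection{Counting templates}
\begin{lemma}\label{lem:count}
We have $\#\lesssim1+\cG/A$. The number of choices of the data in Lemma~\ref{lem:template} with $\cG\le u$ is at most $L_k^C\exp(N^*+u/100)$. If $k\ge k_0$ and there is a mark, then $\cG\ge1.3\tau_k$.
\end{lemma}
\begin{proof}
In this proof, distances in $\T_k$ are measured in units of $D$.

\emph{The template is almost an embedding.} A site near a site of degree other than $6$ is specified by a triangle at the nearest such site and by a lattice vector. A site of large degree has proportionally large strain. So Lemma~\ref{lem:items} gives $|\cK|\lesssim\Gamma/A$.

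The map $\psi$ has degree one and preserves orientation off $\cK$. Hence each point outside $\psi(\cK)$ has exactly one preimage, and the area of all extra sheets is at most the unsigned area of $\cK$. Call a triangle \emph{core} if its image comes within distance $3$ of $\psi(\cK)$. The core triangles, each counted with the number of unit rhombi it meets, number $\lesssim\Gamma/A$. In particular $|V|\le CL_k^2+\Gamma$.

\emph{Low levels.} Let $j\le\min(k,k_0)$, and consider a mark older than step $j$. Suppose that its ball of radius $2000L_{j-1}$ is standard and contains no ball as in (M2). We claim that the last three terms of $\cG$ receive at least $\frac43\tau_j$ from within distance $1000L_{j-1}$, using only tokens older than step $j$. Here $L_{-1}=10^{-5}L_0$.

For $j=0$ this is Lemma~\ref{lem:repair}(1). Consider step $j$. A token has a partner by (M1). A group of older marks has diameter above $L_j/10$, since otherwise it would be neutral, contrary to (M2). In both cases we find two disjoint contributions of at least $\tau_j$. Since $2\tau_j=\frac43\tau_{j+1}$, the claim follows.

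Let $\Pi\subset\T_k$ consist of:
\begin{itemize}
\item the images of all items, and of all $j$-tokens with $j\ge k_0$;
\item one point in each unit rhombus meeting $\psi(\cK)$;
\item one point in each rhombus of side $L_{k_0}$ containing the image of a mark older than step $k_0$.
\end{itemize}
A rhombus of the last kind is either within $N^*L_{k_0}$ of an item or of $\psi(\cK)$, or has gain at least $\tau_{k_0}$ nearby. Therefore $|\Pi|\lesssim1+\cG/A$.

\emph{High levels.} Let $k_0+2\le j<k$, and let $p$ be the image of a mark older than step $j$. We claim that one of the following holds:
\begin{enumerate}
\item[(i)] the annulus around $p$ with radii $L_j/100$ and $1000L_j$ contains a point of $\Pi$, other than a token of step $j$ or later;
\item[(ii)] at least $cL_j$ core triangles lie over the disk of radius $1000L_j$.
\end{enumerate}
Suppose not. Away from the edges of the annulus, $\psi$ is one-to-one and $\ell\ge cL_j/n$. Going once around, the rigid fits change by $N^*A\ll D$. The lattice charts therefore match, and the preimage is a standard annulus.

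Its inner circuit is contractible, so it bounds a disk. Since (ii) fails, graph distances in this disk exceed those suggested by $\psi$ by at most $cL_j$. So the older marks in the disk form one neutral group. By (M2) the annulus contains an item, which is a contradiction.

Alternative (i) holds for $O(|\Pi|)$ dyadic rhombi in all. To see this, take nested nets of $\Pi$ at all dyadic scales. A pair of points at distance about $h$ forces a nearby point to enter the nets at a scale comparable to $h$, and each point enters once. Alternative (ii) holds for $\lesssim\Gamma/A$ rhombi, by summing a geometric series.

\emph{The number of cells.} Let $\cQ$ be the tree of dyadic rhombi, of side at least $1$, that meet $\psi(\cK)$ or contain the image of an item of smaller scale. Initial items lie within a bounded multiple of their scale from a mark. The preceding count bounds their ancestors above scale $L_{k_0+2}$, and each has $\lesssim1$ ancestors below it.

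Any other item $(i,\rho)$ is within graph distance $n\rho$ of an earlier item of scale at most $n\rho$, unless $n\rho\ge L_k$. The image of a connecting path has length $O(n\rho)$ outside $\psi(\cK)$. At scale $h$, these paths and $\psi(\cK)$ add at most
\[
C\,|\{\rho\le h<n\rho\}|+\frac Ch\sum_{n\rho\le h}n\rho+\frac{N^*\Gamma}{Ah}
\]
rhombi, where the set and the sum range over items. Summing over $h$ gives $|\cQ|\lesssim1+\cG/A$.

A cell of size $\ell$ is mapped near a rhombus of $\cQ$ of side about $n\ell$, unless $\ell=L_k/n$. Comparing areas, and allowing for the extra sheets, gives $\#\lesssim1+\cG/A$.

\emph{The number of choices.} Enlarge $\cQ$ by the ancestors of the unit rhombi containing base bonds and tokens. This adds $N^*\cG/A$ nodes at high levels. It adds $O(\log L_{k_0})$ more nodes per step, and $O(\log L_{\max(j,k_0)})$ per $j$-token. The total is $o(\cG)$. The number of subtrees is exponential in their size.

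Given the tree, cover the complement of the core by $\lesssim|\cQ|+1$ balls, on each of which the sites are within $CA\ll D$ of a rigid lattice in the original units. Specify each lattice to within $1/100$ of its spacing. There are $O(1)$ choices given a neighbouring ball, and $O(1)$ choices for a ball of unit size. If there is no core, the first ball has $L_k^C$ choices. This determines the triangulation off the core.

The core is a union of maps of genus at most one. Specify these maps and the rounded positions of their sites, which determine how they are attached. This costs $O(\log D)$ per core triangle, plus $O(\Gamma/D)$.

Given the triangulation, take the centres of the cells from fixed nets at dyadic scales. The cells and the triangles of $\cK$ then form a connected subset of a graph of bounded degree, so there are at most $C^\#|V|$ choices. Each value of the template in $\Omega$ has $O(A^2)$ choices given its neighbours. Base bonds and tokens are determined by their images up to bounded ambiguity, except in the core, where we sum over subsets. This proves the second claim.

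\emph{The lower bound.} Let $\cG_j$ be $\cG$ without the tokens of step $j$ or later. We show by induction on $j\ge k_0$ that $\cG_j\ge1.3\tau_j$ if there is a mark older than step $j$. Let $j'\in[k_0,j]$ be minimal such that there is no token of steps $j',\dots,j-1$.

If $j'=k_0$, the low-level claim and Lemma~\ref{lem:items} give $\cG_j\ge\frac43\tau_{j'}$. Indeed, a non-standard ball or a low-level item from (M2) gives $\Gamma\ge cA^7$. If $j'>k_0$, then (M1) and the induction hypothesis give $\cG_j\ge2\tau_{j'-1}\ge\frac43\tau_{j'}$.

The annuli in (i) at different levels are disjoint, so we also have $\cG_j\gtrsim A(j-j')$. A convex combination of the two bounds, with weights $0.99$ and $0.01$, is at least $1.3(\tau_{j'}+N(j-j'))=1.3\tau_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:peierls}]
By Lemmas~\ref{lem:template} and~\ref{lem:count}, configurations with $\cG\ge u\ge A^2$ have normalized weight at most $L_k^Ce^{-0.97u}$. Severe configurations have $\Gamma\ge cA_0^3$. Marked ones have $\cG\ge1.3\tau_k$ when $k\ge k_0$. The extra factor is harmless because $|V|\le CL_k^2+\Gamma$.
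\end{proof}

\section{Proof of Proposition~\ref{pr:main}}\label{sec:induct}

We transfer the estimate from the torus to an arbitrary boundary condition. Put $L=L_k$. Partition the annulus with radii $2L$ and $10L$ into cells of size $\ell=\max(\sqrt L,\min(L,d)/n)$, where $d$ is the distance to its boundary. Cells with $d\ge2L$ are \emph{middle} cells. The others are \emph{inner} or \emph{outer}.

For each cell insert $1=\pi^{-1}\int e^{-|m_Q(x)-c_Q|^2}dc_Q$. Given $x$, we have $|m_Q(x)-c_Q|\le L/(C\ell_Q)$ for all $Q$ with probability at least $1/2$. On this event the pins do not affect $y$. So we may include their effect on $y$, at the price of a factor $2$ in the numerator of $W_\ff$. In the denominator, doing so only lowers the weight.

Fix the vector $c$ of middle centres. After a Euclidean motion, we may assume on the support of the numerator that $c$ is within $N^*A_k$ of its value for the standard embedding. The \emph{inner data} are the inner centres and the positions just inside radius $2L$. Define the \emph{outer data} likewise. Call data \emph{moderate} if they are within $N^*A_kL/\ell$ of their standard values, with $\ell=1$ for positions. All data in the numerator are moderate.

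Let $K(I,O)$ be the partition function of the annulus with data $I,O$.

\begin{lemma}\label{lem:cross}
For moderate data, $K(I,O)K(I',O')\le2K(I,O')K(I',O)$.
\end{lemma}
\begin{proof}
Interpolate both sets of data linearly. Choose a weight equal to $(n\ell/L)^{20}$ on outer cells and to $D(L/(n\ell))^{20}$ on inner cells, growing exponentially across the middle. It is admissible when $n$ is large.

The change of outer data has weighted source norm $\lesssim A_k$. The derivative of $H$ with respect to the inner data has Lipschitz constant $\lesssim A_k/D$ in the weighted norm. By Lemma~\ref{lem:transport}, the mixed derivative of $\log K$ is $\lesssim A_k^2/D\le\delta$.
\end{proof}

Embed the frame in the standard triangulation of $\T_k$. Let $Z^{\rm flat}(c)$ be the partition function with the middle pins, and let $\mu_c$ be the corresponding law. Let $Z^{\rm def}(c)$ be the total absolute weight with the same pins and some marked disk inserted.

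In the unpinned lattice, exponential concentration and a union bound over rhombi show that every amplitude has mean $\lesssim1$. By \eqref{eq:jensen} and Lemma~\ref{lem:transport}, amplitudes have mean $\lesssim A_k$ under $\mu_c$. So the data are moderate with probability at least $1/2$ under $\mu_c$. Integrating Lemma~\ref{lem:cross} over $I$, $I'$ and $O'$ gives
\begin{equation}\label{eq:ratio}
\sum_\ff|W_\ff(x)|\le C\sup_c\frac{Z^{\rm def}(c)}{Z^{\rm flat}(c)} .
\end{equation}
By Jensen's inequality, the middle pins lower the flat partition function by at most a factor $L^C\exp(N^*A_k^2)$.

If $k\ge k_0$, Proposition~\ref{pr:peierls} bounds \eqref{eq:ratio} by $e^{-1.15\tau_k}$, since $\tau_k\ge A^5$ and $A_k=A^2$. If $k<k_0$, it disposes of the severe configurations. In the remaining ones the triangulation is standard, and we argue directly.

\begin{lemma}\label{lem:normal}
For $k<k_0$, every bond satisfies $|\E_{\mu_c}\partial_{t_b}H+F|\le\delta$.
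\end{lemma}
\begin{proof}
The law of $dv$ under $\mu_c$ has density at most $\exp(N^*A_k^2)$ with respect to the unpinned law. So a function with Lipschitz constant $\eta$ is within $N^*A_k^2\eta$ of its unpinned mean, with exponential tails.

Translating $v$ by a lattice vector of length at most $\sqrt L$ changes each middle $m_Q$ by a centred functional with Lipschitz constant $\lesssim L^{-1/2}$. Thus $\mu_c$ is within $\delta$ of its translates in total variation. The mean force on $b$ is therefore within $\delta$ of the mean of its average over these translates.

That average has Lipschitz constant $\lesssim L^{-1/2}$, so it is within $\delta$ of the unpinned mean. The same concentration and \eqref{eq:force}, with $\ell=L/n$, identify this mean as $-F\pm\delta$.
\end{proof}

Apply Lemma~\ref{lem:repair} with $\Omega$ the whole torus, so that $|t_b|\le CA_0^3$. We may assume $|m_Q-c_Q|\le\ell_Q/2$, and then the repair changes the pins negligibly. The complementary event carries a factor $e^{-L}$, and is negligible by the argument below without pins.

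The free energy has second derivative at least $-\delta\|t\|_2^2$ in the direction $t$. To see this, retain only a fraction $D^{-c}$ of the convex part of $\cE$, and apply the first claim of Proposition~\ref{pr:convex}. By Lemma~\ref{lem:normal}, the offsets multiply $Z^{\rm flat}(c)$ by at most $\exp\sum(t_b^+-t_b^-/2)$. So each step costs $e^{-N}$, with a factor $e^{-\|t\|_1/4}$ to spare. Each $j$-token costs $e^{-\tau_j}$. Steps and tokens have only $L^C=e^{o(N)}$ possible positions.

If no ball as in (M2) occurs, the low-level claim in the proof of Lemma~\ref{lem:count} shows that the total cost is at least $\frac43\tau_k$. These configurations contribute at most $e^{-1.2\tau_k}$.

Otherwise some amplitude is at least $cA_j$ with $j<k$, and $A_j\ge A\cdot A_k$. With offsets $t$, its mean is $\lesssim A_k+\|t\|_2$ by Lemma~\ref{lem:transport}. Either the spare factor or exponential concentration gives a factor $\exp(-A_j/N^*)\le e^{-2\tau_{k_0}}$.

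In all cases $\sum|W_\ff|\le e^{-1.15\tau_k}$. On the support of $\chi_k$, the boundary positions are within $L^C$ of a rigid embedding. Derivatives of the numerator therefore cost a factor $L^C$. So do those of the denominator, by Lemma~\ref{lem:transport}. This completes the induction.\qed

\section{Proof of Theorem~\ref{th:main}}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For a configuration put $\Psi(x)=\sum_b\varpi(|X_b|/D)(X_b/|X_b|)^6$. In a packing, any pair at distance below $\sqrt2D$ is a Delaunay bond. So $\Psi(x)$ agrees with the corresponding sum over pairs of disks up to $\delta|V|$.

Fix $\zeta$ with $|\zeta|=1$. Multiply the weight by $e^{h\operatorname{Re}(\zeta\Psi)}$, with $h$ complex, and repeat the algebraic construction of Section~\ref{sec:scheme} with the same cutoffs. We claim that for $|h|\le10^{-6}L_j^{-2}$, the weights of step $j$ satisfy
\[
\sum_\ff|W^h_\ff|\le Ce^{-1.1\tau_j},\qquad\sum_\ff|W_\ff^h-W_\ff|\le C|h|L_j^2e^{-1.1\tau_j}.
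\]
By induction, the energy changes by at most $4|h|$ per site. So the denominator of $W_\ff$ changes by a factor close to $1$. The numerator obeys the previous bounds, because they allowed a factor $e^{C|V|/L_j^2}$. This proves the first inequality. The Schwarz lemma gives the second.

Now work on $\T_k$ with $h=1/(3\cdot10^6L_k^2)$, the reciprocal of the number of bonds in the standard triangulation. By Proposition~\ref{pr:peierls}, the marked level-$k$ configurations are negligible as $k\to\infty$.

In an unmarked configuration all degrees are $6$. So $\cT$ is a quotient of $\Lambda$, and $X=X^0+dv$ with $X^0$ the differential of a linear map. The sums of $q_\tau$ and of the signed areas depend only on $X^0$. Hence the mean strain is at least $c$ times the distance of $X^0$ from the rigid embeddings. By Lemma~\ref{lem:hole}, applied to all triangles, the quotients for which this distance exceeds $N^*$ are negligible. The same bound shows that the sums rearranged in Section~\ref{sec:scheme} converge absolutely.

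For each remaining quotient, $\E\,dv=0$ and $\E|dv_b|^2\lesssim1$ by Lemma~\ref{lem:transport}. Thus $h\Psi$ is within $\delta$, in mean, of a constant of modulus one. Let $I_0(u)$ be the average of $e^{u\operatorname{Re}\zeta}$ over the unit circle. Averaging over $\zeta$ shows that the hard disk model on $\T_k$ satisfies
\[
\E\,I_0(h|\Psi|)\ge I_0(1)-\delta .
\]
A packing has at most $2|\T_k|/(\sqrt3D^2)$ points, so $h|\Psi|\le1+\delta$. Since $I_0$ is convex and $I_0(0)<I_0(1)$, it follows that $\E\,h|\Psi|\ge1-\delta$.

Let $k\to\infty$ along a subsequence on which the torus measures converge locally. The limit $\bar\mu$ is a translation-invariant Gibbs measure. The order parameter of the torus is the average of its values on the translates of any fixed square. By the triangle inequality, the order parameter of every square therefore has mean modulus at least $1-\delta$ under $\bar\mu$.

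By the ergodic theorem, some ergodic component $\mu$ of $\bar\mu$ has $|\Psi(\mu)|\ge1-\delta$ after rescaling to diameter one. Almost every ergodic component is Gibbs, so we may take $\mu$ to be Gibbs. Since $D\sim\log\lambda$, the theorem follows.
\end{proof}

\end{document}
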